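\documentclass{amsbook}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cr}{C^*_{\rm r}}
\newcommand{\Sm}{\mathcal S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\sn}[2]{\|#1\|_{(#2)}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Equivariant Roe algebras are not rigid}
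\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Roe algebra of a proper metric space determines the space up to coarse equivalence. We prove that the equivariant Roe algebra does not, even for free cocompact actions of hyperbolic groups.

For every $k\geq4$ we give explicit one-ended torsion-free hyperbolic groups, in infinitely many quasi-isometry classes, whose reduced $C^*$-algebra is isomorphic to that of the free group $F_k$. In particular, these free groups are not $C^*$-superrigid. Neither are the orientable surface groups of genus at least three.

The isomorphisms are obtained by integrating derivations with rapidly decreasing coefficients. They also give a classification: within each of two large families of hyperbolic groups, the reduced $C^*$-algebra retains the integral homology and nothing else.
\end{abstract}

\maketitle

\noindent\textbf{MSC 2020:} 46L05, 46L54, 51F30, 20F67.

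\noindent\textbf{Keywords:} Roe algebras; rigidity; reduced group $C^*$-algebras; free groups.

\tableofcontents

\chapter{Introduction}

This paper is about the boundary of \emph{$C^*$-rigidity}, the principle that the operator algebras of index theory remember the large-scale geometry from which they are built. The principle is now a theorem for Roe algebras. We show that it fails for their equivariant versions, and in two families of examples we determine exactly what is remembered.

\section{The Non-rigidity Theorem: background and statement}

The Roe algebra $C^*(X)$ of a proper metric space $X$ is generated by the locally compact operators of finite propagation on an ample $X$-module. \v Spakula and Willett \cite{SW} showed that it determines $X$ up to coarse equivalence for bounded geometry spaces with property A. Property A was removed in \cite{BBFKVW} for uniform Roe algebras and in \cite{MV1} for Roe algebras. Mart\'inez and Vigolo \cite{MV2} then treated all proper metric spaces, and stable isomorphisms as well. In the uniform case one even recovers a bijective coarse equivalence \cite{Vig,Zha}.

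Higher indices on a closed manifold $M$ are defined in a smaller algebra. One lifts an operator to the universal cover $X$ and keeps track of the action of $\Gamma=\pi_1(M)$. The index then lies in the K-theory of the \emph{equivariant Roe algebra} $C^*(X)^\Gamma$, which is the target of the Baum--Connes assembly map. It is natural to ask the rigidity question for this algebra too:
\begin{quote}
If $\Gamma$ and $\Lambda$ act freely, properly and cocompactly on geodesic spaces $X$ and $Y$, and $C^*(X)^\Gamma\cong C^*(Y)^\Lambda$, must $X$ and $Y$ be coarsely equivalent?
\end{quote}
Some coarse information certainly survives. For instance, property A corresponds to exactness of the algebra \cite{Oza}.

Since $C^*(X)^\Gamma$ is the stabilization of the reduced group $C^*$-algebra $\Cr(\Gamma)$, the question is tied to an older one. A group is \emph{$C^*$-superrigid} if no other group has the same reduced $C^*$-algebra. Torsion gives easy failures, such as $\ZZ/4$ and $(\ZZ/2)^2$ or their wreath products with $\ZZ$, but these pairs are quasi-isometric. Whether all torsion-free groups are $C^*$-superrigid is a well-known problem. Positive results cover finitely generated two-step nilpotent groups \cite{ER}, free nilpotent groups \cite{Oml} and certain amalgams \cite{CI}. Free groups of different ranks are told apart by a theorem of Pimsner and Voiculescu \cite{PV}.

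We answer both questions negatively. For positive integers $p_1,\dots,p_n$ let
\[
 B(p_1,\dots,p_n)=\langle x_1,\dots,x_n\mid x_1^{p_1}x_2^{p_2}\cdots x_n^{p_n}\rangle .
\]
Thus $B(1,\dots,1)$ is the free group $F_{n-1}$, and $B(2,\dots,2)$ is the fundamental group of the closed non-orientable surface of genus $n$.

\begin{alphthm}[cf.\ Theorem \ref{thm:B}]\label{A}
Let $n,m\geq5$. Then
\[
 \Cr(B(p_1,\dots,p_n))\cong\Cr(B(q_1,\dots,q_m))
\]
if and only if $n=m$ and $\gcd(p_1,\dots,p_n)=\gcd(q_1,\dots,q_m)$. In particular, if the $p_i$ have no common factor then
\[
 \Cr(B(p_1,\dots,p_n))\cong\Cr(F_{n-1}).
\]
\end{alphthm}

For example, $\langle x_1,\dots,x_5\mid x_1^2x_2^3x_3^2x_4^2x_5^2\rangle$ is a one-ended hyperbolic group with the same reduced $C^*$-algebra as $F_4$. Varying the exponents gives the following.

\begin{alphcor}[cf.\ Corollary \ref{cor:roe}]\label{B}
Let $k\geq4$, and let $F_k$ act on its Cayley tree $Y$. There are torsion-free hyperbolic groups $\Gamma_1,\Gamma_2,\dots$, acting freely, properly and cocompactly on $\mathrm{CAT}(-1)$ complexes $X_1,X_2,\dots$, such that:
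\begin{enumerate}
\item $C^*(X_i)^{\Gamma_i}\cong C^*(Y)^{F_k}$ for every $i$;
\item every $X_i$ has one end and asymptotic dimension two;
\item no two of the spaces $Y,X_1,X_2,\dots$ are coarsely equivalent.
\end{enumerate}
The same holds when $Y$ is the hyperbolic plane and $F_k$ is replaced by the non-orientable surface group of genus $k+1$.
\end{alphcor}

\begin{remark}
By \cite{MV2}, the Roe algebras of these spaces are pairwise non-isomorphic, even stably. So the loss of information happens precisely when one passes to the invariant subalgebra.
\end{remark}

\section{The route to non-rigidity}

The groups above are amalgams of free groups over a cyclic subgroup. We change the amalgamating word by an automorphism of the $C^*$-algebra of one factor. Such an automorphism cannot be induced by the group, and we obtain it by composing flows.

\subsection{Integration of derivations}
Let $F$ be a free group of finite rank, and let $\Sm(F)\subseteq\Cr(F)$ be the algebra of rapidly decreasing functions. A $^*$-derivation annihilated by the canonical trace $\tau$ is the analogue of a divergence-free vector field. Polynomial vector fields of this kind were studied by Voiculescu \cite{Voi}. Analytic changes of variables underlie the free transport of Guionnet and Shlyakhtenko \cite{GS}, which gives $C^*$-isomorphisms for small perturbations. We need vector fields that are only smooth, and flows that exist for all time.

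\begin{alphthm}[cf.\ Theorem \ref{thm:flow}]\label{C}
Every $^*$-derivation $\delta\colon\CC F\to\Sm(F)$ with $\tau\circ\delta=0$ generates a one-parameter group of trace-preserving automorphisms of $\Cr(F)$.
\end{alphthm}

We show that $\delta$ is an operator of order one with respect to word length. The theorem then follows from an energy estimate, in the manner of Nelson's commutator theorem \cite[Section X.5]{RS}.

\subsection{Moving a word}
Let $K$ and $L$ be free groups of finite rank. A cocycle $D$ on $L$ with values in real functions, together with a self-adjoint $T\in\Sm(K)$ of trace zero, defines a derivation on $K*L$ by
\begin{equation}\label{eq:field}
 \delta|_K=0,\qquad \delta(g)=i\sum_{y\in L}D(g)(y)\,yTy^{-1}g\quad(g\in L).
\end{equation}

For finitely supported cocycles, this vector field comes from the recent preprint of OpenAI on the isomorphism of the free group factors \cite{OAI}. There it moves a long word approximately, and a limit is taken in the von Neumann algebra. Also close to our work is Shlyakhtenko's proof that surface group factors are free group factors \cite{Shl}, which shows that a commutator is freely complemented in the factor of $F_2$. We quote these two works from memory and have not consulted work that may have followed them. No proof below depends on them. Their isomorphisms have no $C^*$-algebraic counterpart, because the K-groups involved differ.

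Theorem \ref{C} lets us use cocycles of infinite support. We can then solve $D(v)=1$ \emph{exactly} for suitable non-primitive words $v$, and the flow carries $v$ to $e^{iT}v$. Every commutator in $K$ is a product of such exponentials, so several flows in succession carry $v$ to another group element.

\begin{alphthm}[cf.\ Lemma \ref{lem:movable} and Theorem \ref{thm:move}]\label{D}
Let $v\in L$ be the commutator of two basis letters, or a product of two non-trivial words in disjoint sets of basis letters. For every $\kappa\in[K,K]$ there is a trace-preserving automorphism of $\Cr(K*L)$ that fixes $K$ pointwise and sends $v$ to $\kappa v$.
\end{alphthm}

\subsection{Putting the steps together}
Here is the argument for the example following Theorem \ref{A}. Take $K=F(x_1,x_2)$, $L=F(x_3,x_4)$ and $v=x_3^2x_4^2$. Since $2$ and $3$ are coprime, $x_1^2x_2^3$ agrees modulo $[K,K]$ with a member $u$ of some basis of $K$. Then $uv$ belongs to a basis of $F_4=K*L$. By Theorem \ref{D}, an automorphism of $\Cr(F_4)$ sends $uv$ to $w=x_1^2x_2^3x_3^2x_4^2$. Adjoining a square root of $(uv)^{-1}$ to $F_4$ gives $F_4$ again, whereas adjoining a square root of $w^{-1}$ gives $B(2,3,2,2,2)$. The two amalgams therefore have the same reduced $C^*$-algebra.

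\section{Classification and its consequences}

The method is not limited to one relator. Take any finite presentation complex and add two handles to each of its $2$-cells. We call the resulting fundamental group a \emph{two-handle group}. It has a presentation
\begin{equation}\label{eq:handles}
 \langle x_1,\dots,x_n,\ a_j,b_j,a_j',b_j'\ (1\leq j\leq m)\mid r_j[a_j,b_j][a_j',b_j']\ (1\leq j\leq m)\rangle ,
\end{equation}
where $r_1,\dots,r_m$ are arbitrary words in the $x_i$. All these groups are torsion-free and hyperbolic. They include the free groups of finite rank and the orientable surface groups $\Sigma_g$ of genus $g\geq2$.

\begin{alphthm}[cf.\ Theorem \ref{thm:handles}]\label{E}
For two-handle groups $\Gamma$ and $\Lambda$, the following are equivalent:
\begin{enumerate}
\item $\Cr(\Gamma)\cong\Cr(\Lambda)$;
\item $\Cr(\Gamma)$ and $\Cr(\Lambda)$ have isomorphic K-groups;
\item $\Gamma$ and $\Lambda$ have isomorphic integral homology.
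\end{enumerate}
\end{alphthm}

So K-theory classifies this family of $C^*$-algebras, although they are not nuclear outside the trivial cases.

\begin{alphcor}[cf.\ Corollary \ref{cor:last}]\label{F}
For $g\geq3$ we have $\Cr(\Sigma_g)\cong\Cr(\Sigma_2*F_{2g-4})$. Moreover, for every $k\geq1$ there are finitely presented torsion-free groups of asymptotic dimensions $k$ and $2k$ with isomorphic reduced $C^*$-algebras.
\end{alphcor}

\begin{remark}
Our argument needs five generators, and it does not decide whether $F_2$ and $F_3$ are $C^*$-superrigid. It says nothing about full group $C^*$-algebras.
\end{remark}

\section{Structure of the paper}

Chapters \ref{ch:prelim} and \ref{ch:geom} collect the analytic and the geometric background. Theorem \ref{C} is proved in Chapter \ref{ch:flow} and Theorem \ref{D} in Chapter \ref{ch:move}. These two chapters contain the main argument. Chapter \ref{ch:main} deduces the remaining results.

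\medskip\noindent\textbf{Assumptions and notation:}
groups are countable and discrete, $e$ is the identity and $[g,h]=ghg^{-1}h^{-1}$. We regard a group $G$ as a set of unitaries in $\Cr(G)$, and elements of $\Cr(G)$ as functions in $\ell^2(G)$. The canonical trace $\tau(x)=x(e)$ is faithful, and $\langle x,y\rangle=\tau(x^*y)$. An unadorned $\|\cdot\|$ is an operator norm. We write $G\sim G'$ when $\Cr(G)\cong\Cr(G')$.

\chapter{Functional analytic preliminaries}\label{ch:prelim}

\section{Rapidly decreasing functions}

Let $F$ be a free group with a fixed finite basis, and let $|g|$ be the word length. Let $P_n$ be the projection of $\ell^2(F)$ onto the functions supported on words of length $n$. Put $\Omega=\sum_n(1+n)P_n$. For integers $s\geq0$ define
\[
 \sn xs=\|\Omega^sx\|_{\ell^2},\qquad \Sm(F)=\{x\mid \sn xs<\infty\text{ for all }s\}.
\]
This is a Fr\'echet space in which $\CC F$ is dense.

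\begin{theorem}[Haagerup \cite{Haa}, Jolissaint \cite{Jol1,Jol2}]\label{thm:RD}
We have $\|x\|\leq2\sn x2$. The space $\Sm(F)$ is a dense $^*$-subalgebra of $\Cr(F)$ with jointly continuous multiplication. It is closed under the holomorphic functional calculus of $\Cr(F)$.
\end{theorem}

We also use the following bound, which is obtained by estimating one block diagonal at a time. For a linear map $R\colon\CC F\to\ell^2(F)$,
\begin{equation}\label{eq:schur}
 \|P_mRP_n\|\leq\beta_{|m-n|}\ \text{ for all }m,n\quad\Longrightarrow\quad\|R\|\leq2\sum_{j\geq0}\beta_j .
\end{equation}

\section{Commutators as products of exponentials}

\begin{lemma}\label{lem:exp}
Let $K$ be free of finite rank and let $\kappa\in[K,K]$. Then $\kappa=e^{iT_1}\cdots e^{iT_m}$ for some self-adjoint $T_j\in\Sm(K)$ with $\tau(T_j)=0$.
\end{lemma}

\begin{proof}
We may assume that $K$ has rank at least two. Then $\Cr(K)$ has stable rank one \cite{DHR}, so a unitary with trivial $K_1$-class is connected to $1$ in the unitary group \cite{Rie}. This applies to $\kappa$, since $K_1$ is abelian.

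Subdivide a path from $1$ to $\kappa$. Approximate each intermediate point by some $y\in\Sm(K)$, and replace $y$ by $y(y^*y)^{-1/2}$. By Theorem \ref{thm:RD} this gives unitaries $1=u_0,u_1,\dots,u_m=\kappa$ in $\Sm(K)$ with $\|u_j-u_{j-1}\|<1$. The elements $T_j=-i\log(u_{j-1}^*u_j)$ are self-adjoint, lie in $\Sm(K)$, and satisfy $\kappa=e^{iT_1}\cdots e^{iT_m}$.

It remains to adjust the traces. By \cite{PV}, $\tau(K_0(\Cr(K)))=\ZZ$. So the de la Harpe--Skandalis determinant \cite{HS} is a homomorphism from the identity component of the stable unitary group to $\RR/2\pi\ZZ$, and it sends $e^{iT}$ to $\tau(T)$. It vanishes on $[g,h]$ for $g,h\in K$, because
\[
 \diag([g,h],1,1)=[\diag(g,g^{-1},1),\diag(h,1,h^{-1})]
\]
is a commutator of elements of the identity component. Hence $\sum_j\tau(T_j)\in2\pi\ZZ$. Replacing each $T_j$ by $T_j-\tau(T_j)1$ therefore leaves the product unchanged.
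\end{proof}

\section{Amalgams}

The next lemma is the functoriality of reduced amalgamated free products, in the form we need.

\begin{lemma}\label{lem:amalgam}
Let $C\leq G_1$, and let $\iota,\iota'\colon C\to G_2$ be injective homomorphisms. Let $G$ and $G'$ be the amalgams $G_1*_CG_2$ formed with $\iota$ and $\iota'$. Suppose that $\theta$ is a trace-preserving automorphism of $\Cr(G_2)$ with $\theta(\iota(c))=\iota'(c)$ for all $c\in C$. Then there is a trace-preserving isomorphism $\Cr(G)\to\Cr(G')$ which is the identity on $G_1$ and equals $\theta$ on $G_2$.
\end{lemma}

\begin{proof}
The two prescriptions agree on $C$. They define a homomorphism $\pi$ from $G$ to the unitary group of $\Cr(G')$. We claim that $\tau(\pi(g))=0$ for $g\neq e$. This is clear for $g\in C$.

Let $E\colon\Cr(G_2)\to\Cr(\iota'(C))$ be the conditional expectation that restricts functions to $\iota'(C)$. For $y\in G_2\smallsetminus\iota(C)$ and $c\in C$ we have
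\[
 \tau(\theta(y)\iota'(c)^{-1})=\tau(y\,\iota(c)^{-1})=0 ,
\]
so $E(\theta(y))=0$. Applying $\mathrm{id}-E$ to approximants from $\CC G_2$ shows that $\theta(y)$ lies in the norm-closed span of $G_2\smallsetminus\iota'(C)$.

Every $g\in G\smallsetminus C$ is an alternating product of elements of $G_1\smallsetminus C$ and $G_2\smallsetminus\iota(C)$. So $\pi(g)$ lies in the closed span of non-empty alternating products of elements of $G_1\smallsetminus C$ and $G_2\smallsetminus\iota'(C)$. These are non-trivial in $G'$, which proves the claim.

As the traces are faithful, $\|x\|=\lim_k\tau((x^*x)^k)^{1/2k}$ in both algebras. Hence $\pi$ extends to a trace-preserving embedding of $\Cr(G)$. Its image contains $G_1$ and $\theta(\Cr(G_2))=\Cr(G_2)$, so it is onto.
\end{proof}

\chapter{Coarse geometric setup}\label{ch:geom}

In this chapter we describe the spaces on which our groups act and show how to tell them apart. The arguments are standard.

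\section{Equivariant Roe algebras}

Let $\Gamma$ act properly and cocompactly by isometries on a proper metric space $X$. The algebra $C^*(X)^\Gamma$ is the closure of the $\Gamma$-invariant locally compact operators of finite propagation on an ample, locally free equivariant module. By \cite[Section 5.3]{WY},
\begin{equation}\label{eq:roe}
 C^*(X)^\Gamma\cong\Cr(\Gamma)\otimes\mathcal K(\ell^2).
\end{equation}
If $X$ is geodesic, then it is quasi-isometric to $\Gamma$. Coarse equivalences between geodesic spaces are quasi-isometries.

\section{Negatively curved models}\label{sec:models}

Let $n\geq3$, and let $P$ be a sphere with $n$ holes, carrying a hyperbolic metric with geodesic boundary. Attach the $i$-th boundary curve to a new circle by a locally isometric covering of degree $p_i$. The resulting complex has fundamental group $B(p_1,\dots,p_n)$. We denote its universal cover by $X(p_1,\dots,p_n)$. Complexes of this kind are studied in \cite{Laf}.

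For the group \eqref{eq:handles}, start from a rose with $n$ petals. For each $r_j\neq e$, attach a hyperbolic surface of genus two with one geodesic boundary curve along the geodesic loop representing $r_j^{-1}$. For each $r_j=e$, wedge on a closed hyperbolic surface of genus two.

In both cases the universal cover is a tree of $\mathrm{CAT}(-1)$ spaces glued along geodesic lines or points. It is therefore $\mathrm{CAT}(-1)$ \cite[Chapter II.11]{BH}. So all these groups are torsion-free and hyperbolic, and have finite two-dimensional classifying spaces.

\begin{lemma}\label{lem:K}
For each of these groups $\Gamma$,
\[
 K_0(\Cr(\Gamma))\cong\ZZ\oplus H_2(\Gamma;\ZZ)\quad\text{and}\quad K_1(\Cr(\Gamma))\cong H_1(\Gamma;\ZZ).
\]
\end{lemma}

\begin{proof}
Hyperbolic groups satisfy the Baum--Connes conjecture \cite{MY}. So the K-groups are the K-homology groups of the classifying space. For a $2$-complex these are $H_0\oplus H_2$ and $H_1$.
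\end{proof}

\section{Distinguishing the spaces}

For a proper hyperbolic geodesic space $X$, let $\val(X)$ be the supremum of the number of components of $\partial X\smallsetminus\{\xi,\zeta\}$ over pairs of distinct points $\xi,\zeta\in\partial X$. It is a quasi-isometry invariant; see \cite{Bow} for a thorough study of such cut pairs.

\begin{proposition}\label{prop:geom}
Suppose that $p_i\geq2$ for all $i$, and let $X=X(p_1,\dots,p_n)$. Then $X$ contains a convex copy of $\HH^2$, has one end, and has asymptotic dimension two. Moreover, $\max_ip_i\leq\val(X)<\infty$.
\end{proposition}

\begin{proof}
Call the copies of the universal cover of $P$ \emph{chambers}, and the lifts of the circles \emph{walls}. Their incidence graph is a tree. A wall over the $i$-th circle lies in exactly $p_i$ chambers.

Consider a subtree which contains all the walls of each of its chambers, and exactly two chambers at each of its walls. The corresponding subspace is convex. It is a complete simply connected surface of curvature $-1$, hence a copy of $\HH^2$. A geodesic line is either a wall or follows a path in the tree, so it lies in such a subspace.

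Thus any two points of $\partial X$ lie on a circle in $\partial X$. In particular, $\partial X$ is connected and has no cut point. It follows that $X$ has one end, and that $\partial X$ is locally connected \cite{BM}. The asymptotic dimension is at least that of $\HH^2$. It is at most two because the group is an amalgam of two free groups \cite{BD}.

Let $W$ be a wall over the $i$-th circle. Its complement has $p_i$ components. A ray from a point of $W$ to a point of $\partial X\smallsetminus\partial W$ enters one of them and diverges from $W$. This defines a locally constant map from $\partial X\smallsetminus\partial W$ onto a set with $p_i$ elements. Hence $\val(X)\geq p_i$.

For the upper bound, fix a visual metric on $\partial X$. By cocompactness there is $\varepsilon>0$ such that every pair of distinct points has a translate $\{\xi,\zeta\}$ at distance at least $2\varepsilon$. By compactness and local connectedness there is $\eta>0$ such that points less than $\eta$ apart lie in a connected set of diameter less than $\varepsilon$.

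Each component of $\partial X\smallsetminus\{\xi,\zeta\}$ is open. It accumulates at both $\xi$ and $\zeta$, as there is no cut point. So it contains a point at distance exactly $\varepsilon$ from $\xi$, and therefore at distance at least $\varepsilon$ from $\zeta$. Points chosen in this way in different components are at least $\eta$ apart. Their number is thus bounded independently of $\xi$ and $\zeta$.
\end{proof}

\chapter{The integration theorem}\label{ch:flow}

Throughout this chapter, $F$ is a free group with a finite basis $\mathcal B$, and $\delta\colon\CC F\to\Sm(F)$ is a linear map satisfying
\[
 \delta(xy)=\delta(x)y+x\delta(y),\qquad\delta(x^*)=\delta(x)^*,\qquad\tau(\delta(x))=0 .
\]
Applying the last identity to $x^*y$ shows that $\delta$ is skew-symmetric:
\begin{equation}\label{eq:skew}
 \langle\delta x,y\rangle=-\langle x,\delta y\rangle\qquad(x,y\in\CC F).
\end{equation}
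Our aim is the following.

\begin{theorem}[cf.\ Theorem \ref{C}]\label{thm:flow}
The map $\delta$ extends to a continuous derivation of $\Sm(F)$. There is a one-parameter group $(\theta_t)_{t\in\RR}$ of trace-preserving $^*$-automorphisms of $\Cr(F)$ which preserve $\Sm(F)$ and satisfy
\[
 \frac{d}{dt}\theta_t(x)=\theta_t(\delta x)=\delta(\theta_t(x))\qquad(x\in\Sm(F))
\]
in the topology of $\Sm(F)$.
\end{theorem}

\section{The first-order estimate}

For $j\geq0$ put
\[
 \gamma_j=\sum_{c\in\mathcal B\cup\mathcal B^{-1}}\ \sum_{r>j}r\,\sn{P_r\delta(c)}0 .
\]
Each $\delta(c)$ lies in $\Sm(F)$, so $\gamma_j$ decreases faster than every power of $j$.

\begin{proposition}\label{prop:blocks}
For all $m,n\geq0$ we have $\|P_m\delta P_n\|\leq\min(m,n)\,\gamma_{|m-n|}$.
\end{proposition}

\begin{proof}
By \eqref{eq:skew}, $P_n\delta P_m=-(P_m\delta P_n)^*$. So we may assume that $m\geq n$. We may also assume that $n\geq1$, because $\delta(1)=0$.

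Let $x$ be supported on words of length $n$. For $1\leq i\leq n$ and a letter $c\in\mathcal B\cup\mathcal B^{-1}$, let $x_{i,c}(p,q)=x(pcq)$ if $|p|=i-1$, $|q|=n-i$ and the product $pcq$ is reduced. Let $x_{i,c}(p,q)=0$ otherwise. The function $x_{i,c}$ has $\ell^2$-norm at most $\sn x0$. The Leibniz rule gives
\[
 \delta x=\sum_{i,c}\ \sum_{r\geq0}z_{i,c,r},\qquad\text{where}\quad z_{i,c,r}=\sum_{p,q}x_{i,c}(p,q)\;p\,(P_r\delta(c))\,q .
\]
Fix $i,c,r$, and write $\eta=P_r\delta(c)$. It suffices to prove that $P_mz_{i,c,r}=0$ when $r\leq m-n$, and that in general
\begin{equation}\label{eq:term}
 \sn{P_mz_{i,c,r}}0\leq r\,\sn x0\sn\eta0 .
\end{equation}

Consider $p,h,q$ of lengths $i-1$, $r$ and $n-i$ with $|phq|=m$. Let $k$ be the number of letters of $h$ that cancel in $ph$, and $l$ the number that cancel in $hq$. If $k+l\geq r$, we can write $h=h_1h_2$ so that $h_1$ cancels entirely against $p$ and $h_2$ cancels entirely against $q$. Then
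\[
 |phq|\leq|ph_1|+|h_2q|=n-1-r<m,
\]
which is a contradiction. So $k+l<r$, and there are reduced factorizations
\[
 p=p'y,\qquad h=y^{-1}h'w^{-1},\qquad q=wq'
\]
with $|y|=k$, $|w|=l$ and $h'\neq e$. The product $p'h'q'=phq$ is reduced, so $m=n-1+r-2(k+l)$. This forces $r>m-n$. It also determines $k+l$, which leaves at most $r$ possible pairs $(k,l)$.

Fix one such pair. It determines the lengths of $p'$, $h'$ and $q'$, so a word $g$ of length $m$ has just one reduced factorization $g=p'h'q'$ with those lengths. The pair $(k,l)$ contributes to the coefficient of $g$ a number of modulus at most
\[
 \sum_{y,w}|x_{i,c}(p'y,wq')|\;|\eta(y^{-1}h'w^{-1})| .
\]
Here $y$ and $w$ have lengths $k$ and $l$, and only terms with $p'y$, $wq'$ and $y^{-1}h'w^{-1}$ reduced are included. By the Cauchy--Schwarz inequality, the square of this sum is at most
\[
 \Bigl(\sum_{y,w}|x_{i,c}(p'y,wq')|^2\Bigr)\Bigl(\sum_{y,w}|\eta(y^{-1}h'w^{-1})|^2\Bigr),
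\]
where each factor now runs over all $y,w$ for which its own products are reduced. The first factor depends only on $(p',q')$, and the second only on $h'$. Summing over $p',h',q'$ gives at most $\sn x0^2\sn\eta0^2$. Adding the contributions of the pairs $(k,l)$ proves \eqref{eq:term}.
\end{proof}

\begin{remark}
The trace condition is essential in this proof. If $h$ is cancelled completely, then $p$ and $q$ may go on cancelling against each other, and the counting above breaks down. Such terms only occur in blocks that decrease length. Skew-symmetry lets us bound those blocks through their adjoints.
\end{remark}

\begin{corollary}\label{cor:order}
For every $s\geq0$, the operators $\Omega^s\delta\,\Omega^{-s-1}$ and $R_s=\Omega^s\delta\,\Omega^{-s}-\delta$ are bounded on $\ell^2(F)$.
\end{corollary}

\begin{proof}
Let $j=|m-n|$, so that $1+\max(m,n)\leq(1+n)(1+j)$. By Proposition \ref{prop:blocks}, the $(m,n)$-block of the first operator has norm at most $(1+j)^s\gamma_j$.

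We have $R_0=0$. For $s\geq1$, the mean value theorem gives
\[
 |(1+m)^s-(1+n)^s|\leq s\,j\,(1+j)^{s-1}(1+n)^{s-1}.
\]
Hence
\[
 \|P_mR_sP_n\|\leq\frac{|(1+m)^s-(1+n)^s|}{(1+n)^s}\,\min(m,n)\,\gamma_j\leq s(1+j)^s\gamma_j .
\]
Both bounds are summable in $j$, so \eqref{eq:schur} applies.
\end{proof}

\section{Construction of the flow}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By Corollary \ref{cor:order}, for every $s$ there is $C_s$ with $\sn{\delta x}s\leq C_s\sn x{s+1}$. So $\delta$ extends continuously to $\Sm(F)$. The extension is again a skew-symmetric $^*$-derivation, since multiplication is continuous.

\smallskip\noindent\emph{Step 1: finite-dimensional approximations.}
For $N\geq1$ let $Q_N=P_0+\dots+P_N$ and $\delta_N=Q_N\delta Q_N$. This operator is skew-adjoint and of finite rank, so $U^N_t=\exp(t\delta_N)$ is unitary. We have
\[
 \Omega^sU^N_t\Omega^{-s}=\exp\bigl(t(\delta_N+Q_NR_sQ_N)\bigr).
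\]
The exponent is a skew-adjoint operator plus one of norm at most $|t|\,\|R_s\|$. Therefore
\begin{equation}\label{eq:energy}
 \sn{U^N_tx}s\leq e^{|t|\|R_s\|}\sn xs\qquad\text{for every }N.
\end{equation}

\smallskip\noindent\emph{Step 2: convergence.}
Note that $\delta-\delta_N=(1-Q_N)\delta+Q_N\delta(1-Q_N)$, and that $\sn{(1-Q_N)y}s\leq N^{-1}\sn y{s+1}$. Hence
\begin{equation}\label{eq:tail}
 \sn{(\delta-\delta_N)y}s\leq N^{-1}(C_s+C_{s+1})\sn y{s+2}.
\end{equation}
Apply \eqref{eq:energy} and \eqref{eq:tail} to Duhamel's formula
\[
 U^N_tx-U^M_tx=\int_0^tU^N_{t-r}(\delta_N-\delta_M)U^M_rx\,dr .
\]
For $t$ in a bounded interval, the $(s)$-norm of this difference is at most a constant times $(N^{-1}+M^{-1})\sn x{s+2}$. So for $x\in\Sm(F)$ the elements $U^N_tx$ converge in $\Sm(F)$, locally uniformly in $t$. Denote the limit by $\theta_t(x)$.

The linear map $\theta_t$ preserves the $\ell^2$-norm. Using \eqref{eq:energy} and \eqref{eq:tail} once more, we may pass to the limit in the integral equations for $U^N_t$. This gives
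\[
 \theta_t(x)=x+\int_0^t\delta(\theta_r(x))\,dr=x+\int_0^t\theta_r(\delta x)\,dr ,
\]
which is the required differential equation.

\smallskip\noindent\emph{Step 3: multiplicativity.}
By skew-symmetry, a differentiable curve $z(t)$ in $\Sm(F)$ with $\dot z=\delta z$ has constant $\ell^2$-norm. It is therefore determined by $z(0)$. The curves
\[
 \theta_t(x)\theta_t(y),\qquad\theta_t(x)^*,\qquad\theta_{t+r}(x),\qquad1
\]
all solve this equation. They must equal $\theta_t(xy)$, $\theta_t(x^*)$, $\theta_t(\theta_r(x))$ and $\theta_t(1)$ respectively. Thus $(\theta_t)$ is a group of $^*$-automorphisms of $\Sm(F)$.

Each $\theta_t$ extends to a unitary $U_t$ of $\ell^2(F)$ fixing $1$. Conjugation by $U_t$ carries left multiplication by $x$ to left multiplication by $\theta_t(x)$. So $\theta_t$ preserves the operator norm and the trace, and extends to $\Cr(F)$.
\end{proof}

\chapter{Moving words by automorphisms}\label{ch:move}

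We now construct the derivations \eqref{eq:field} and use their flows to change a relator.

\section{Movable words}

Let $L$ be free with finite basis $\mathcal B$. A map $D\colon L\to\Sm(L)$ is a \emph{cocycle} if $D(gh)=D(g)+gD(h)$.

\begin{definition}
An element $v\in L$ is \emph{movable} if there is a cocycle $D$, whose values are real-valued functions in $\Sm(L)$, such that $D(v)=1$. Here $1$ is the unit of $\Sm(L)$.
\end{definition}

A movable element is non-trivial, because $D(e)=0$.

\begin{lemma}\label{lem:movable}
The following elements are movable:
\begin{enumerate}
\item $[a,b]$, where $a,b\in\mathcal B$ are distinct;
\item $v_1v_2$, where $v_1,v_2\neq e$ are words in disjoint subsets of $\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\in\mathcal B$, the Fox derivative $\partial_c\colon L\to\ZZ L$ is the cocycle with value $1$ on $c$ and $0$ on the other basis letters \cite{Fox}. Put
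\[
 \Delta_v=\sum_{c\in\mathcal B}(\partial_cv)(\partial_cv)^* .
\]
Suppose that $\Delta_v$ is invertible in $\Cr(L)$. By Theorem \ref{thm:RD} the inverse lies in $\Sm(L)$. It is real-valued, since its pointwise complex conjugate is also an inverse. Then
\[
 D(g)=\sum_{c\in\mathcal B}(\partial_cg)(\partial_cv)^*\Delta_v^{-1}
\]
is a cocycle of the required kind. So it suffices to bound $\Delta_v$ from below.

Write $\ell(g)=(1-g)(1-g)^*=2-g-g^{-1}$. Two non-commuting elements $g,h\in L$ generate a free group of rank two. Kesten's theorem \cite{Kes} then gives
\begin{equation}\label{eq:kesten}
 \ell(g)+\ell(h)\geq4-2\sqrt3>0 .
\end{equation}

In case (1), $\partial_av=1-aba^{-1}$ and $\partial_bv=(1-aba^{-1}b^{-1}a^{-1})a$. Hence
\[
 \Delta_v=\ell(aba^{-1})+\ell(aba^{-1}b^{-1}a^{-1}),
\]
and \eqref{eq:kesten} applies.

In case (2), we use the identity $g-1=\sum_c(\partial_cg)(c-1)$. It expresses $g-1$ as a row times a column of norm at most $2|\mathcal B|^{1/2}$. So $\ell(g)\leq4|\mathcal B|\,\Delta_g$ for every $g\in L$. As $v_1$ and $v_2$ have no letter in common,
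\[
 \Delta_v=\Delta_{v_1}+v_1\Delta_{v_2}v_1^{-1}\geq\frac{\ell(v_1)+\ell(v_1v_2v_1^{-1})}{4|\mathcal B|},
\]
and \eqref{eq:kesten} applies again.
\end{proof}

\section{Construction of the automorphisms}

\begin{theorem}[cf.\ Theorem \ref{D}]\label{thm:move}
Let $K$ and $L$ be free groups of finite rank, let $v\in L$ be movable, and let $\kappa\in[K,K]$. There is a trace-preserving automorphism of $\Cr(K*L)$ that fixes $\Cr(K)$ pointwise and sends $v$ to $\kappa v$.
\end{theorem}

\begin{proof}
Let $F=K*L$, with the union of the two bases. Fix a self-adjoint $T\in\Sm(K)$ with $\tau(T)=0$. We first find a trace-preserving automorphism that fixes $\Cr(K)$ and sends $v$ to $e^{iT}v$.

For $\xi\in\Sm(L)$ put
\[
 \sigma(\xi)=\sum_{y\in L}\xi(y)\,yTy^{-1}.
\]
The function $T$ is supported on $K\smallsetminus\{e\}$. The elements $yky^{-1}$, with $y\in L$ and $k\in K\smallsetminus\{e\}$, are pairwise distinct and have length $2|y|+|k|$. Therefore $\sn{\sigma(\xi)}s\leq2^s\sn\xi s\sn Ts$, and $\sigma(\xi)\in\Sm(F)$. Moreover, $\sigma(g\xi)=g\sigma(\xi)g^{-1}$ for $g\in L$.

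Let $V$ be the real vector space of self-adjoint elements of $\Sm(F)$ that are supported on conjugates of elements of $K\smallsetminus\{e\}$. The group $F$ acts on $V$ by conjugation, and $\sigma(\xi)\in V$ when $\xi$ is real-valued. Let $D$ witness that $v$ is movable. Then $\sigma\circ D$ is a cocycle on $L$ for the conjugation action. As $F$ is a free product, it extends uniquely to a map $\beta\colon F\to V$ with
\[
 \beta|_K=0,\qquad\beta(gh)=\beta(g)+g\beta(h)g^{-1}.
\]
Define $\delta(g)=i\beta(g)g$, and extend linearly. The cocycle identity makes $\delta$ a derivation. It preserves adjoints because $\delta(g^{-1})=-ig^{-1}\beta(g)=\delta(g)^*$.

We check that $\tau\circ\delta=0$. By the Leibniz rule and the trace property, $\tau(\delta(gh))=\tau(\delta(hg))$. So $\tau\circ\delta$ is constant on conjugacy classes. It thus vanishes on every conjugate of an element of $K$. If $g$ is not such a conjugate, then $g^{-1}$ is outside the support of $\beta(g)$, and again $\tau(\delta(g))=i\beta(g)(g^{-1})=0$.

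Let $(\theta_t)$ be the flow given by Theorem \ref{thm:flow}. It fixes $K$, and hence $\Cr(K)$, because $\delta|_K=0$. Since $\beta(v)=\sigma(1)=T$, we obtain
\[
 \frac d{dt}\theta_t(v)=\theta_t(iTv)=iT\,\theta_t(v).
\]
Therefore $\theta_1(v)=e^{iT}v$.

Finally, write $\kappa=e^{iT_1}\cdots e^{iT_m}$ as in Lemma \ref{lem:exp}. Let $\theta^{(j)}$ be the automorphism just constructed for $T_j$. Each of these fixes $\Cr(K)$, so
\[
 \theta^{(m)}\circ\dots\circ\theta^{(1)}(v)=e^{iT_1}\cdots e^{iT_m}v=\kappa v .\qedhere
\]
\end{proof}

\begin{remark}
The restriction to $[K,K]$ cannot be dropped. The element $v=[a,b]$ has trivial class in $K_1(\Cr(K*L))$, which is the abelianization of $K*L$. So $\kappa v$ can be the image of $v$ under an automorphism only if $\kappa\in[K,K]$.
\end{remark}

\section{Changing a relator}

\begin{proposition}\label{prop:relator}
Let $A$ and $H$ be groups, let $u\in A$, and let $h\in H$ have infinite order. Let $v$ be a movable element of a free group $L$ of finite rank. If $K\leq A$ is free of finite rank and $\kappa\in[K,K]$, then
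\[
 (A*L*H)/\langle\!\langle uvh\rangle\!\rangle\ \sim\ (A*L*H)/\langle\!\langle u\kappa vh\rangle\!\rangle .
\]
\end{proposition}

\begin{proof}
Take the automorphism of $\Cr(K*L)$ given by Theorem \ref{thm:move}. Apply Lemma \ref{lem:amalgam} to $A*L=A*_K(K*L)$. This extends it to a trace-preserving automorphism $\theta$ of $\Cr(A*L)$ that fixes $A$. In particular, $\theta(uv)=u\kappa v$.

Both $uv$ and $u\kappa v$ have infinite order, as $v\neq e$. The two groups in the statement are the amalgams of $H$ and $A*L$ that identify $h^{-1}$ with $uv$ and with $u\kappa v$ respectively. A second application of Lemma \ref{lem:amalgam} finishes the proof.
\end{proof}

\chapter{Non-rigidity phenomena}\label{ch:main}

It remains to combine Proposition \ref{prop:relator} with some linear algebra over $\ZZ$. We use that every matrix in $GL_n(\ZZ)$ is induced by an automorphism of $F_n$.

\section{The one-relator family}

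\begin{theorem}[cf.\ Theorem \ref{A}]\label{thm:B}
For $n\geq5$, the isomorphism class of $\Cr(B(p_1,\dots,p_n))$ determines, and is determined by, the numbers $n$ and $d=\gcd(p_1,\dots,p_n)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:K}, the $K_1$-group is $\ZZ^{n-1}\oplus\ZZ/d$. It determines $n$ and $d$.

For the converse, we first show that
\begin{equation}\label{eq:euclid}
 B(p_1,p_2,p_3,\dots,p_n)\sim B(q,q,p_3,\dots,p_n),\qquad q=\gcd(p_1,p_2).
\end{equation}
Let $A=K=F(x_1,x_2)$, $L=F(x_3,x_4)$ and $H=F(x_5,\dots,x_n)$. Put
\[
 v=x_3^{p_3}x_4^{p_4},\qquad h=x_5^{p_5}\cdots x_n^{p_n}.
\]
Then $v$ is movable by Lemma \ref{lem:movable}, and $h\neq e$ because $n\geq5$.

Some matrix in $GL_2(\ZZ)$ sends $(p_1,p_2)$ to $(q,q)$. So an automorphism of $K$ sends $x_1^{p_1}x_2^{p_2}$ to a word $u$ with exponent sums $(q,q)$. The relator $uvh$ then defines a group isomorphic to $B(p_1,\dots,p_n)$. We have $x_1^qx_2^q=u\kappa$ for some $\kappa\in[K,K]$, and \eqref{eq:euclid} follows from Proposition \ref{prop:relator}.

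Permuting the exponents cyclically does not change the group. So \eqref{eq:euclid} applies to any two adjacent exponents. Apply it to the positions $(1,2),(2,3),\dots,(n-1,n)$ in turn. The last two exponents are then equal to $d$, and all the others are multiples of $d$. Apply it next to the positions $(n-2,n-1),\dots,(1,2)$. This gives $B(p_1,\dots,p_n)\sim B(d,\dots,d)$.
\end{proof}

\begin{corollary}\label{cor:roe}
Corollary \ref{B} holds.
\end{corollary}

\begin{proof}
Consider the groups $B(2,\dots,2,p)$ with $k+1$ generators and $p\geq3$, acting on the spaces $X(2,\dots,2,p)$. By Theorem \ref{thm:B}, they are $\sim$-equivalent to $F_k$ when $p$ is odd, and to the surface group $B(2,\dots,2)$ when $p$ is even. By \eqref{eq:roe}, the corresponding equivariant Roe algebras are isomorphic.

By Proposition \ref{prop:geom}, these spaces have one end and asymptotic dimension two. Their invariants $\val$ are finite, at least $3$, and tend to infinity with $p$. For either parity we may therefore choose a subsequence along which the invariants are distinct. None of these spaces is coarsely equivalent to the tree, which has infinitely many ends, or to $\HH^2$, for which $\val=2$.
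\end{proof}

\section{Classification of two-handle groups}

For $d\geq1$ let
\[
 M_d=\langle x,a,b,a',b'\mid x^d[a,b][a',b']\rangle .
\]
Note that $M_1=F_4$.

\begin{theorem}[cf.\ Theorem \ref{E}]\label{thm:handles}
Every two-handle group $\Gamma$ satisfies
\begin{equation}\label{eq:normal}
 \Gamma\sim F_k*M_{d_1}*\dots*M_{d_t}*\underbrace{\Sigma_2*\dots*\Sigma_2}_{f},
\end{equation}
where $1<d_1\mid d_2\mid\dots\mid d_t$. The integers $k,f,d_1,\dots,d_t$ are determined by
\[
 H_1(\Gamma;\ZZ)\cong\ZZ^{k+4t+4f}\oplus\bigoplus_{i=1}^t\ZZ/d_i,\qquad H_2(\Gamma;\ZZ)\cong\ZZ^f .
\]
Consequently, the three conditions of Theorem \ref{E} are equivalent.
\end{theorem}

\begin{proof}
Let $\Gamma$ be given by \eqref{eq:handles}. Fix an index $j$, and let $A_j$ be the group obtained by omitting the $j$-th relator and the letters $a_j,b_j,a_j',b_j'$.

The group $A_j$ is built from $F(x_1,\dots,x_n)$ in steps, one for each $i\neq j$. If $r_i\neq e$, the step is an amalgam with $F(a_i,b_i,a_i',b_i')$ over an infinite cyclic group. If $r_i=e$, it is a free product with $\Sigma_2$. So $F(x_1,\dots,x_n)$ embeds in $A_j$, and so does $F(a_i,b_i,a_i',b_i')$ whenever $i\neq j$ and $r_i\neq e$.

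We apply Proposition \ref{prop:relator} with
\[
 A=A_j,\quad u=r_j,\quad L=F(a_j,b_j),\quad v=[a_j,b_j],\quad H=F(a_j',b_j'),\quad h=[a_j',b_j'].
\]
It shows that the following two operations preserve $\Cr(\Gamma)$.
\begin{enumerate}
\item Replace $r_j$ by any word with the same exponent sums. For this take $K=F(x_1,\dots,x_n)$.
\item Replace $r_j$ by $r_jr_i^{\pm1}$, where $i\neq j$. We may assume $r_i\neq e$. Take $K=F(a_i,b_i,a_i',b_i')$, and note that $r_i^{-1}=[a_i,b_i][a_i',b_i']\in[K,K]$ in $A_j$.
\end{enumerate}
We may also permute the relators, and apply an automorphism of $F(x_1,\dots,x_n)$ to all the $r_j$ at once. Neither changes the isomorphism type of $\Gamma$.

These operations bring the matrix of exponent sums of the $r_j$ into Smith normal form. By (1), we may then assume that for some $\rho$ the words $r_1,\dots,r_\rho$ are positive powers of $x_1,\dots,x_\rho$, with each exponent dividing the next, and that the remaining $r_j$ are trivial. The resulting group is a free product of a free group, groups $M_d$ and copies of $\Sigma_2$. Absorbing the factors $M_1=F_4$ into the free group gives \eqref{eq:normal}.

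The right-hand side of \eqref{eq:normal} is a two-handle group with the stated homology. By Lemma \ref{lem:K}, $\Gamma$ has the same homology. So groups with isomorphic homology have the same normal form, which is the implication (3)$\Rightarrow$(1) of Theorem \ref{E}. The implication (1)$\Rightarrow$(2) is trivial. The implication (2)$\Rightarrow$(3) follows from Lemma \ref{lem:K}, since the homology is finitely generated and vanishes above degree two.
\end{proof}

\begin{corollary}\label{cor:last}
Corollary \ref{F} holds.
\end{corollary}

\begin{proof}
The group $\Sigma_g$ has the form \eqref{eq:handles} with $m=1$, $n=2g-4$ and $r_1=[x_1,x_2]\cdots[x_{2g-5},x_{2g-4}]$. Its normal form is $F_{2g-4}*\Sigma_2$.

For the second statement let $\Gamma=B(2,3,2,2,2)$. The reduced $C^*$-algebra of a direct product is the minimal tensor product of those of the factors. So Theorem \ref{thm:B} gives $\Gamma^k\sim(F_4)^k$. Asymptotic dimension is subadditive under products \cite{BD}, so these groups have asymptotic dimension at most $2k$ and $k$ respectively. Equality holds because they coarsely contain $(\HH^2)^k$ and $\RR^k$.
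\end{proof}

\begin{thebibliography}{BBFKVW}

\bibitem[BBFKVW]{BBFKVW} F. Baudier, B. Braga, I. Farah, A. Khukhro, A. Vignati and R. Willett, \emph{Uniform Roe algebras of uniformly locally finite metric spaces are rigid}, Invent. Math. 230 (2022).

\bibitem[BD]{BD} G. Bell and A. Dranishnikov, \emph{Asymptotic dimension}, Topology Appl. 155 (2008).

\bibitem[BM]{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Bow]{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CI]{CI} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018).

\bibitem[DHR]{DHR} K. Dykema, U. Haagerup and M. R\o rdam, \emph{The stable rank of some free product $C^*$-algebras}, Duke Math. J. 90 (1997).

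\bibitem[ER]{ER} C. Eckhardt and S. Raum, \emph{$C^*$-superrigidity of 2-step nilpotent groups}, Adv. Math. 338 (2018).

\bibitem[Fox]{Fox} R. Fox, \emph{Free differential calculus I}, Ann. of Math. 57 (1953).

\bibitem[GS]{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014).

\bibitem[Haa]{Haa} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem[HS]{HS} P. de la Harpe and G. Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier 34 (1984).

\bibitem[Jol1]{Jol1} P. Jolissaint, \emph{K-theory of reduced $C^*$-algebras and rapidly decreasing functions on groups}, K-Theory 2 (1989).

\bibitem[Jol2]{Jol2} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).

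\bibitem[Kes]{Kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem[Laf]{Laf} J.-F. Lafont, \emph{Diagram rigidity for geometric amalgams of free groups}, J. Pure Appl. Algebra 209 (2007).

\bibitem[MV1]{MV1} D. Mart\'inez and F. Vigolo, \emph{$C^*$-rigidity of bounded geometry metric spaces}, Publ. Math. IH\'ES 141 (2025).

\bibitem[MV2]{MV2} D. Mart\'inez and F. Vigolo, \emph{A rigidity framework for Roe-like algebras}, arXiv preprint, 2024.

\bibitem[MY]{MY} I. Mineyev and G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002).

\bibitem[Oml]{Oml} T. Omland, \emph{Free nilpotent groups are $C^*$-superrigid}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[OAI]{OAI} OpenAI, preprint on the isomorphism of the free group factors, 2026 (cited from memory).

\bibitem[Oza]{Oza} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris 330 (2000).

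\bibitem[PV]{PV} M. Pimsner and D. Voiculescu, \emph{K-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982).

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics II}, Academic Press, 1975.

\bibitem[Rie]{Rie} M. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987).

\bibitem[Shl]{Shl} D. Shlyakhtenko, preprint on the $\mathrm{II}_1$ factors of Fuchsian groups, 2026 (cited from memory).

\bibitem[SW]{SW} J. \v Spakula and R. Willett, \emph{On rigidity of Roe algebras}, Adv. Math. 249 (2013).

\bibitem[Vig]{Vig} A. Vignati, \emph{The rigidity problem for uniform Roe algebras}, arXiv:2602.01998.

\bibitem[Voi]{Voi} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002).

\bibitem[WY]{WY} R. Willett and G. Yu, \emph{Higher index theory}, Cambridge University Press, 2020.

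\bibitem[Zha]{Zha} T. Zhang, \emph{Isomorphism rigidity of uniform Roe algebras over arbitrary uniformly locally finite coarse spaces}, arXiv:2607.15096.

\end{thebibliography}

\end{document}
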